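\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Rigidity of the Sine-Gordon Breathers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Generalities.}

We study the time-periodic, localized solutions of
\begin{equation}\label{nlw}
u_{tt}-u_{xx}+g(u)=0 .
\end{equation}
The function $g$ is odd and analytic near the origin, with
\[
g(u)=u+N(u),\qquad N(u)=\sum_{m\geq3,\ m\ \mathrm{odd}}g_mu^m,\qquad g_3<0 .
\]

A {\em breather} of period $T$ is a real $C^2$ solution $u\not\equiv0$ such that $u(x,t+T/2)=-u(x,t)$, and such that $(u,u_x)(x,\cdot)$ tends to zero in $H^1\times L^2$ of a period as $|x|\to\infty$. It is {\em one-humped} if $\int_0^Tu^2\,dt$ is nondecreasing in $x$ up to some point and nonincreasing after it.

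For $T>2\pi$ we put
\[
\tau=\frac{2\pi t}{T},\qquad y=\frac{2\pi x}{T},\qquad
\nu=\Big(\frac{T}{2\pi}\Big)^2=1+\mu,\qquad \mu=\kappa^2,\qquad
S=\frac{\kappa}{\cosh\kappa y}.
\]
With $\Box=\partial_\tau^2-\partial_y^2$, the equation becomes
\begin{equation}\label{scaled}
\Box u+\nu g(u)=0 .
\end{equation}
For $g=\sin u$ there is a one-humped breather of every period $T>2\pi$:
\begin{equation}\label{sg}
u=4\arctan(S\cos\tau).
\end{equation}

The sine is expected to be alone in having such a family, up to the scaling $g(u)\mapsto\alpha g(u/\alpha)$. Three kinds of evidence are known.

Kichenassamy \cite{K} expanded a possible breather in powers of $\varepsilon=\kappa/\sqrt\nu$. He showed that convergence of this series in a disc of radius greater than $1/\sqrt2$ forces $g$ to be a sine. He did not derive this convergence from the existence of breathers.

Birnir, McKean and Weinstein \cite{BMW} and Denzler \cite{D1,D2} showed that the family (\ref{sg}) does not persist along a nontrivial deformation of the sine. Their results concern the first two orders of perturbation theory. They do not exclude a sequence of nonlinearities which have breather families and converge to the sine.

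Gomide, Guardia, Seara and Zeng \cite{GGSZ} excluded small breathers with one hump whenever a certain Stokes constant is not zero. This constant vanishes at the sine, and therefore on an analytic hypersurface through it. On that hypersurface the question remained open.

\subsection{Results.}

Our main result is that {\em the sine is isolated}. If $g$ is close to the sine and has one-humped breathers for infinitely many periods, then
\[
g(u)=\frac{\sin\alpha u}{\alpha}.
\]
Theorem 4 (Section 5) proves this for periods tending to $2\pi$. Closeness is then required only on an arbitrarily small disc around $u=0$. Theorem 5 (Section 6) proves it for breathers of finite amplitude, with periods in $(2\pi,T_1]$ for any $T_1<6\pi$.

The first two steps of the proof apply to {\em every} $g$, close to the sine or not.

Theorem 1 (Section 2) is an alternative. Either there are only finitely many one-humped breathers with period near $2\pi$, up to translation, or the series of \cite{K} converges for small $\varepsilon$ and gives a breather for every such period.

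Theorem 2 (Section 3) shows that in the second case all but finitely many Taylor coefficients of $g$ are given by universal polynomials, with rational coefficients, in the preceding ones. The nonlinearities with small breathers, subject to a given bound, thus lie in an algebraic variety of {\em finite dimension}.

Theorem 3 (Section 4) shows that the tangent space of this variety at the sine is trivial once the scaling is fixed. A tangent vector is a priori only a formal power series, so the analytic results of \cite{BMW,D1} do not apply to it. We use a $p$-adic argument instead. It transports the cancellation of poles from an arbitrarily small disc, where Theorem 1 provides it, to poles which lie far outside.

We fall short of the full conjecture. We do not prove that the variety has no other points, far from the sine. We also do not treat nonlinearities which are not odd, the case $g_3=0$, or breathers with several humps. Earlier work, and what we take from it, is discussed in the Appendix.

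\section{Convergence of the Series in the Amplitude.}

\subsection{Statement of the result.}

By scaling $u$, we may assume $g_3=-1/6$. Let $\mathcal G(r,M)$ be the set of odd functions, holomorphic and bounded by $M$ in $|u|<r$, with $g_1=1$ and $g_3=-1/6$. Complex coefficients are allowed. In this Section, constants depend only on $r$ and $M$ unless otherwise stated.

Functions of $\tau$ are measured in the algebra norm $\sum_q|f_q|$, where $f=\sum f_qe^{iq\tau}$. We write $f=f^1+f^\perp$, where $f^1$ contains the harmonics $q=\pm1$.

Since $S_y^2=S^2(\mu-S^2)$, equation (\ref{scaled}) for a function of $S$ and $\tau$ reads
\begin{equation}\label{Seq}
u_{\tau\tau}-\mu E^2u+S^2E(E+1)u+\nu g(u)=0,\qquad E=S\partial_S .
\end{equation}
We understand it harmonic by harmonic. It is polynomial in $\mu$.

\begin{theorem}
There are positive numbers $\mu_1<\mu_0<s_0^2$, and for each $g\in\mathcal G(r,M)$ a function
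\[
\mathbf u_g(S,\tau,\mu)=\sum_{l\geq1,\ l,\,q\ \mathrm{odd}}\mathbf u_{lq}(\mu)S^le^{iq\tau},
\]
even in $\tau$ and holomorphic for $|S|<s_0$, $|\mu|<\mu_0$, with the following properties.
\begin{enumerate}
\item The coefficient $\mathbf u_{11}(\mu)$ never vanishes. If $g$ depends holomorphically on a parameter, so does $\mathbf u_g$.
\item If $g$ is real, every one-humped breather with $0<\mu\leq\mu_1$ is a translate of $\mathbf u_g(\kappa/\cosh\kappa y,\tau,\mu)$.
\item If such breathers exist for infinitely many $\mu\in(0,\mu_1]$, then $\mathbf u_g$ solves (\ref{Seq}) for all $|\mu|<\mu_0$, and it is a breather for all $0<\mu<\mu_0$.
\end{enumerate}
\end{theorem}

We call $g$ {\em admissible} if $\mathbf u_g$ solves (\ref{Seq}) for all $|\mu|<\mu_0$.

\vspace{1ex}
{\em Remarks:}
\begin{enumerate}
\item In case 3, the expansion of $\mathbf u_g$ in powers of $\varepsilon$ is the first formal solution of \cite{K}, by the uniqueness statement in Theorem 1 of that paper. This series therefore converges for small $\varepsilon$.
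\item The breathers are not assumed to be small. Their smallness is part of the conclusion.
\end{enumerate}

\subsection{Proof of Theorem 1.}

We first identify a breather with the solution which decays at $+\infty$. We continue that solution to complex $y$, up to a fixed distance from the poles of $S$. We then show that its principal part at these poles solves a fixed point problem which is holomorphic in $\mu$ in a full disc.

\subsubsection{The tail of a breather.}

\begin{lemma}
Let $0<\mu<8$, and let $u$ be a breather. After a translation in $\tau$,
\begin{equation}\label{tail}
u=c\,e^{-\kappa y}\cos\tau+O(e^{-3\kappa y})\qquad(y\to+\infty)
\end{equation}
with $c>0$, and no other solution has the same behavior. The function $u$ is even in $\tau$, and even in $y$ about some point $y_0$. If $u$ is one-humped, then $m(y)=\int u^2\,d\tau$ is nonincreasing for $y\geq y_0$.
\end{lemma}

{\em Proof:} Let $G'=g$ and $G(0)=0$. The quantity
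\[
\mathcal H=\int_0^{2\pi}\big(\tfrac12u_y^2+\tfrac12u_\tau^2-\nu G(u)\big)\,d\tau
\]
is independent of $y$, hence zero. With $L^2$ norms, this gives
\[
\|u_y\|^2+(1-\nu/9)\|u^\perp_\tau\|^2\leq\mu\|u^1\|^2+C\|u\|_{H^1}^4 .
\]
Thus $\|u\|_{H^1}+\|u_y\|\leq C\|u^1\|$ for large $y$, and
\[
u^1_{yy}=\mu u^1+O(\|u^1\|^3).
\]
It follows that $\|u^1\|''\geq(\mu-o(1))\|u^1\|$, so $u$ decays exponentially at any rate below $\kappa$. The harmonics $|q|\geq3$ are oscillatory because $\nu<9$, and they are given by Duhamel's formula from $+\infty$. Variation of constants now gives (\ref{tail}) with $c\geq0$.

The difference $\delta$ of two solutions with the same $c$ is $O(e^{-3\kappa y})$ and satisfies
\[
|\delta(y)|\leq C\int_y^\infty e^{\kappa(y'-y)}e^{-2\kappa y'}|\delta(y')|\,dy' .
\]
It therefore vanishes for large $y$, and then everywhere, by uniqueness for the Cauchy problem in $y$. In particular $c\neq0$, and $u$ is even in $\tau$.

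The same analysis at $-\infty$ gives $u(2y_0-y,\tau)=\pm u(y,\tau)$ for some $y_0$. The minus sign would give $u(y_0,\cdot)=0$. Then $\mathcal H=0$ would give $u_y(y_0,\cdot)=0$, and $u$ would vanish. The last assertion follows from the symmetry about $y_0$. \hfill$\square$

\subsubsection{The decaying solution for complex $y$.}

Let $R$ be large and $\kappa R$ small. For $y=y_1+iy_2$, set
\[
d=\kappa^{-1}\big(\sinh\kappa y_1+2|\cos\kappa y_2|\big),\qquad b=\min(d,1/\kappa),
\]
\[
\mathcal D=\{\,\sinh\kappa y_1>-|\cos\kappa y_2|,\ \ d>R\,\}.
\]
This domain is invariant under $y\mapsto y+i\pi/\kappa$, and under $y\mapsto y+s$ for $s\geq0$. Since $|\cosh\kappa y|^2=\sinh^2\kappa y_1+\cos^2\kappa y_2$, the functions $|S|$ and $1/d$ are comparable on $\mathcal D$. Moreover,
\begin{equation}\label{dd}
\partial d/\partial y_1=\cosh\kappa y_1\geq\max\big(1,\,d/(3b)\big).
\end{equation}

We consider holomorphic functions on $\mathcal D$ which are even in $\tau$, have only odd harmonics, and change sign under $y\mapsto y+i\pi/\kappa$. We use the norms
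\[
\|f\|_n=\sum_q\sup_{\mathcal D}d^n|f_q| .
\]

\begin{lemma}
For a suitable $R$ and all small $\kappa$, equation (\ref{scaled}) has a solution $U$ of this kind with
\[
\|U-AS\cos\tau\|_3\leq C,\qquad A=4/\sqrt\nu .
\]
\end{lemma}

{\em Proof:} The function $U^0=AS\cos\tau-\frac1{192}A^3S^3\cos3\tau$ solves (\ref{scaled}) up to an error $O(S^5)$. For $w=U-U^0$ the equation takes the form
\begin{align*}
w^1_{yy}-\mu w^1+6S^2w^1&=\big[-8S^2\cos^2\tau\;w^\perp+\mathcal R(w)\big]^1=:F^1,\\
(w_q)_{yy}+(q^2-\nu)w_q&=\big[-8S^2\cos^2\tau\;w+\mathcal R(w)\big]_q=:F_q\qquad(|q|\geq3).
\end{align*}
The remainder $\mathcal R$ consists of terms of orders $S^5$, $S^4w$ and $Sw^2$. On the ball $\|w\|_3\leq R$ it is bounded by $C$ in the norm $\|\cdot\|_5$, and its Lipschitz constant is at most $C/R$.

We integrate both equations from $+\infty$ along horizontal lines. For $|q|\geq3$, with $k_q=\sqrt{q^2-\nu}$, we take
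\[
w_q(y)=\int_0^\infty k_q^{-1}\sin(k_qs)\,F_q(y+s)\,ds .
\]
By (\ref{dd}), this gives $\|w^\perp\|_3\leq CR^{-1}\|F^\perp\|_5$.

For the first equation, let $\xi=\kappa y$. The homogeneous solutions
\[
\zeta_1=S_y,\qquad
\zeta_2=\kappa^{-5}\zeta_1\big[\tfrac32(\xi-\tfrac{i\pi}2)+\tfrac14\sinh2\xi-\coth\xi\big]
\]
have Wronskian $1$. The bracket has derivative $\cosh^4\xi/\sinh^2\xi$, so it vanishes to fifth order at $\xi=i\pi/2$. Hence, on the part of $\mathcal D$ where $0\leq\mathrm{Im}\,\xi\leq\pi$,
\[
|\zeta_1|\leq C/(db),\qquad|\zeta_2|\leq Cdb^2 .
\]
We take
\[
w^1(y)=\int_0^\infty\big[\zeta_1(y)\zeta_2(y+s)-\zeta_2(y)\zeta_1(y+s)\big]F^1(y+s)\,ds .
\]
The kernel is invariant under $y\mapsto y+i\pi/\kappa$, so it suffices to estimate the integral in this strip. Along the line of integration $b/d$ is nonincreasing. By (\ref{dd}),
\[
\int_0^\infty|\zeta_1|d^{-5}\,ds\leq Cd^{-6},\qquad
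\int_0^\infty|\zeta_2|d^{-5}\,ds\leq Cb^3d^{-4},
\]
where the right-hand sides are evaluated at $y$. As $b\leq d$, we find $\|w^1\|_3\leq C\|F^1\|_5$.

In the norm $\|w^1\|_3+R^{1/2}\|w^\perp\|_3$, the resulting map sends $0$ to a point of size at most $C$. Its Lipschitz constant is at most $CR^{-1/2}$. For large $R$ it has a fixed point of size at most $2C$. \hfill$\square$

\vspace{1ex}
We now fix $R$. Let $g$ be real, and let $u$ be a one-humped breather with $\kappa$ small. By Lemma 1, a translate of $u$ coincides with $U$ for real $y\geq-1/(2\kappa)$. There, Lemma 2 and Cauchy's inequality give
\[
m'(y)=-2\pi A^2\kappa S^2\big(\tanh\kappa y+O(\kappa^2)\big).
\]
Thus $m'<0$ for $y>C\kappa$, and $m'>0$ for $-1/(2\kappa)\leq y<-C\kappa$. Since $m'(y_0)=0$ and $m$ is nonincreasing after $y_0$, we must have $|y_0|\leq C\kappa$.

We move $y_0$ to the origin, and put $z=y-i\pi/(2\kappa)$. The function $u$ is holomorphic in the half-plane $\mathrm{Re}\,z\geq0$, outside discs of a fixed radius $R'$ centered at the points $ij\pi/\kappa$, $j\in\mathbb Z$. It is even in $y$, so it extends by reflection to the whole plane outside these discs. The extension is bounded, is odd in $z$, and changes sign under $z\mapsto z+i\pi/\kappa$.

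Now $S=-i\kappa/\sinh\kappa z$. For any fixed $\rho>2R'$ and for small $\kappa$, Lemma 2 therefore gives
\begin{equation}\label{annulus}
\sum_q\ \sup_{\rho/2\leq|z|\leq2\rho}|u_q-v^0_q|\leq C\rho^{-3}+C_\rho\kappa,
\qquad v^0:=-\frac{4i\cos\tau}{z}.
\end{equation}

\subsubsection{An equation for the principal part.}

We work in the Banach algebra of series $f=\sum f_{lq}z^{-l}e^{iq\tau}$, $l\in\mathbb Z$, with the norm
\[
\|f\|=\sum|f_{lq}|\rho^{-l}.
\]
The unknown $v$ is even in $\tau$ and contains only terms with $l\geq1$ and $l$, $q$ odd. We take $\rho$ large, and we let $\mu$ be {\em complex}, with $|\mu|<\mu_0:=\rho^{-4}$.

For odd $l$, put
\[
\sigma_l(z)=\sum_{j\in\mathbb Z}\frac{(-1)^j}{(z+ij\pi/\kappa)^{l}}
=\frac1{(l-1)!}\,\partial_z^{\,l-1}\frac{\kappa}{\sinh\kappa z},
\qquad
\mathcal Ev=\sum v_{lq}\sigma_l(z)e^{iq\tau}.
\]
The closed form for $l=1$, and the series for $l\geq3$, give $\|\sigma_l-z^{-l}\|\leq C|\mu|\rho^{2-l}$. Hence $\mathcal E$ is holomorphic in $\mu$, and $\|\mathcal E-I\|\leq C\rho^{-2}$.

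Suppose that $v$ is the principal part at $z=0$ of a breather $u$ as above. Each harmonic of $u-\mathcal Ev$ is entire, bounded and antiperiodic, so $u=\mathcal Ev$. The principal part of (\ref{scaled}) is therefore
\begin{equation}\label{pp}
(q^2-1)v_{lq}+(l-1)(l-2)v_{l-2,q}=f_{lq}\quad(l\geq1),\qquad f=\mu v+\nu N(\mathcal Ev).
\end{equation}

This system is overdetermined. We omit one equation for each $q$, namely the one with $l=l_q$. Here $l_{\pm1}=1$, and for $|q|\geq3$, $l_q$ is the least odd $l$ such that
\[
(l-1)(l-2)>\rho^2(q^2-1).
\]
Thus $l_q$ is comparable to $\rho|q|$ when $|q|\geq3$.

\begin{lemma}
If $\rho$ is large, the remaining equations have exactly one solution $v=v^0+w$ in the ball
\begin{equation}\label{ball}
\|w^1\|+\rho^{1/4}\|w^\perp\|\leq\rho^{-3/2}.
\end{equation}
It is holomorphic in $\mu$, and in any parameter on which $g$ depends holomorphically.
\end{lemma}

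{\em Proof:} Let $|q|\geq3$, and write $V_l=|v_{lq}|\rho^{-l}$, $F_l=|f_{lq}|\rho^{-l}$. We solve the equations with $l<l_q$ upwards, for $v_{lq}$. We solve those with $l>l_q$ downwards from infinity, for $v_{l-2,q}$. By the choice of $l_q$,
\[
V_l\leq V_{l-2}+\frac{F_l}{q^2-1}\quad(l<l_q),\qquad
V_{l-2}\leq V_l+\frac{\rho^2F_l}{(l-1)(l-2)}\quad(l>l_q).
\]
There is thus a unique summable solution, and
\[
\sum V_l\leq C\Big(\frac{l_q}{q^2}+\frac{\rho^2}{l_q}\Big)\sum F_l\leq C\rho\sum F_l .
\]
In other words, $\|w^\perp\|\leq C\rho\|f^\perp\|$.

On the ball (\ref{ball}) we have
\[
f=-\tfrac16(v^0)^3+8z^{-2}\cos^2\tau\;w+\mathcal R(w),
\]
where $\|\mathcal R\|\leq C\rho^{-4}$, and $\mathcal R$ has Lipschitz constant at most $C\rho^{-5/2}$. For $q=\pm1$, the terms in $v^0$ cancel, and the equations with $l\geq3$ become
\[
\big[(l-1)(l-2)-6\big]w_{l-2,q}=\big[8z^{-2}\cos^2\tau\;w^\perp+\mathcal R(w)\big]_{lq}.
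\]
The factor on the left has modulus at least $4$ for odd $l$. Hence
\[
\|w^1\|\leq C\|w^\perp\|+\rho^2\|\mathcal R\| .
\]

In the norm of (\ref{ball}), the map so defined sends the ball into one of radius $C\rho^{-7/4}$. Its Lipschitz constant is at most $C\rho^{-1/4}$. The map is holomorphic in the parameters, and so is its fixed point. \hfill$\square$

\subsubsection{End of proof.}

Fix $\rho$, and let $s_0=1/(4\rho)$. Since $\sigma_1=iS$ and $\partial_z^2=\mu E^2-S^2E(E+1)$, each $\sigma_l$ is a polynomial in $S$ and $\mu$, odd in $S$. If $|S|<s_0$, the corresponding point $z$ lies at distance at least $2\rho$ from all the poles, so $|\sigma_l|\leq C\rho^{-l}$. Therefore
\[
\mathbf u_g:=\sum v_{lq}(\mu)\,\sigma_l\,e^{iq\tau}
\]
is holomorphic for $|S|<s_0$, $|\mu|<\mu_0$, and is bounded by $C/\rho$. Its first coefficient is
\[
\mathbf u_{11}=i\sum_lv_{l1}\frac{\mu^{(l-1)/2}}{(l-1)!}=2+O(\rho^{-1/2}).
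\]
This proves part 1.

By (\ref{annulus}), the principal part of a one-humped breather lies in the ball (\ref{ball}) as soon as $\mu\leq\mu_1$, with $\mu_1$ small. It satisfies all the equations (\ref{pp}), so it is the solution of Lemma 3. This proves part 2.

In case 3, every harmonic of the left-hand side of (\ref{Seq}), evaluated on $\mathbf u_g$, is holomorphic in $\mu$. It vanishes on a set which accumulates inside the disc, so it vanishes identically. For the same reason $\mathbf u_g$ is real when its arguments are.

Comparing coefficients in (\ref{Seq}) for $\mu>0$ shows, by induction on $l$, that $\mathbf u_{lq}=0$ for $|q|>l$. Hence $\mathbf u_g$ is analytic in $\tau$. For $0<\mu<\mu_0$ and real $y$ we have $S\leq\kappa<s_0$, so $\mathbf u_g$ is a breather. This proves Theorem 1.

\section{Reduction to Finitely Many Coefficients.}

\subsection{Statement of the result.}

We now use the second formal solution of \cite{K}. It is the series
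\begin{equation}\label{second}
U=\sum_{|q|\leq l,\ l,\,q\ \mathrm{odd}}U_{lq}(\mu)\,s^le^{iq\tau},\qquad U_{1,\pm1}=1,
\end{equation}
where $s$ is a constant multiple of $e^{-\kappa y}$. Its coefficients are determined for $l\geq3$ by
\begin{equation}\label{rec}
\big[q^2-1+\mu(l^2-1)\big]U_{lq}=\nu\,[N(U)]_{lq}.
\end{equation}
Each $U_{lq}$ is a polynomial in $g_3,\ldots,g_l$ with coefficients in $\mathbb Q(\mu)$. Poles can occur only at the points
\[
\mu_{lq}=-\frac{q^2-1}{l^2-1},
\]
which accumulate at $0$. For the sine,
\begin{equation}\label{sgs}
U=4\arctan(S\cos\tau),\qquad S=\frac{s/2}{1+s^2/(16\mu)},
\end{equation}
so there is no pole other than $\mu=0$.

Let $L\geq7$ be an odd integer such that $8/(L^2-1)<\mu_0$.

\begin{theorem}
If $g\in\mathcal G(r,M)$ is admissible, no $U_{lq}$ has a pole in $0<|\mu|<\mu_0$. Moreover, there are polynomials $P_l$ with rational coefficients, independent of $g$, $r$ and $M$, such that
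\begin{equation}\label{Pl}
g_l=P_l(g_3,g_5,\ldots,g_{l-2})\qquad\text{for all odd }l\geq L .
\end{equation}
In particular, an admissible $g$ is determined by $g_5,\ldots,g_{L-2}$.
\end{theorem}

{\em Remark:} The absence of each pole is a polynomial condition on $g_5,\ldots,g_{L-2}$, once (\ref{Pl}) has been substituted. These conditions define the variety mentioned in the Introduction.

\subsection{Proof of Theorem 2.}

Let $a=\mathbf u_{11}(\mu)$ and $s=2\kappa a\,e^{-\kappa y}$. Then
\[
S=\frac{s/a}{1+s^2/(4\mu a^2)} .
\]
Substituting this in $\mathbf u_g$ gives a power series in $s$ which solves (\ref{scaled}) and begins with $2s\cos\tau$. Its coefficients are holomorphic for $0<|\mu|<\mu_0$, because $a\neq0$. They equal the $U_{lq}$ for $\mu>0$, since (\ref{rec}) then has a unique solution. This proves the first assertion.

For $l\geq L$, the point $\mu_{l3}$ lies in the punctured disc. By (\ref{rec}), the function $[N(U)]_{l3}$ vanishes there. Now
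\[
[N(U)]_{l3}=\binom{l}{(l-3)/2}g_l+R_l,\qquad R_l\in\mathbb Q(\mu)[g_3,\ldots,g_{l-2}].
\]
Let $P_l$ be the constant term of the Laurent expansion of $-R_l$ at $\mu_{l3}$, divided by the binomial coefficient. Then (\ref{Pl}) holds, and the proof is complete.

\vspace{1ex}
By (\ref{sgs}), the coefficients of the sine also satisfy (\ref{Pl}).

\section{The Linearized Pole Conditions.}

\subsection{Statement of the result.}

In this Section $U$ denotes the series (\ref{sgs}). Let $\Delta$ be an odd {\em formal} power series with complex coefficients. There is a unique series $W$ of the form (\ref{second}), with $W_{1,\pm1}=0$, such that
\begin{equation}\label{lin}
\mathcal LW=-\nu\Delta(U),\qquad\mathcal L=\Box+\nu\cos U,
\end{equation}
provided $\Delta=O(u^3)$. Its coefficients are rational in $\mu$.

\begin{theorem}
Assume $\Delta(u)=O(u^5)$. If there is a punctured neighborhood of $\mu=0$ in which no coefficient of $W$ has a pole, then $\Delta=0$.
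\end{theorem}

{\em Remark:} The normalization $\Delta=O(u^5)$ removes the direction $u\cos u-\sin u$, which comes from scaling. No bound on the coefficients of $\Delta$ is assumed.

\subsection{Proof of Theorem 3.}

We turn the hypothesis into linear relations with rational coefficients. One family of these relations bounds the denominators of a solution. With this bound, the relations become $p$-adically continuous in $l$, and we can pass from large $l$ to $l=q+2$.

\vspace{1ex}
{\em Step 1: A solution of the homogeneous equation.}

Put $V=S\cos\tau$, $Q=1+V^2$ and $X=-S_y/S$. Let $\theta=ky+\Omega\tau$, where $k^2-\Omega^2=\nu$. We claim that
\begin{equation}\label{chi}
\chi=e^\theta\,\frac{k^2+\mu-2kX+(\Omega^2-1)V^2-2\Omega VV_\tau}{Q}
\end{equation}
satisfies $\mathcal L\chi=0$.

To check this, set $\psi=\frac12\log Q-\log S$ and $B=\nu(\cos U-1)=-8\nu V^2/Q^2$. Then
\[
\chi=e^\theta\big(\Omega^2-1+2\nu Q^{-1}-2k\psi_y-2\Omega\psi_\tau\big).
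\]
We have $X_y=S^2$, $X^2=\mu-S^2$, and
\[
\Box V=(2S^2-\nu)V,\qquad V_\tau^2-V_y^2=S^2Q-\nu V^2 .
\]
These relations give
\[
4\Box\psi=B,\qquad 2\nu(\Box+B)Q^{-1}=B-4\nu\psi_{yy},
\]
\[
(\Box+B)\psi_\tau=2\nu\,\partial_\tau Q^{-1},\qquad
(\Box+B)\psi_y=-2\nu\,\partial_yQ^{-1}.
\]
Replace $k^2$ by $\Omega^2+\nu$ in $e^{-\theta}\mathcal L\chi$. The four identities say that the coefficients of $\Omega^2$, $1$, $\Omega$ and $k$ vanish, and the terms in $k\Omega$ cancel.

\vspace{1ex}
{\em Step 2: The relations.}

Fix an odd $q\geq3$, and let $l>q$ be odd and so large that $\mu=\mu_{lq}$ lies in the given neighborhood. We may take $e^\theta=s^{-l}e^{-iq\tau}$ in (\ref{chi}), with $k^2=\mu l^2$ and $\Omega^2=-q^2$.

For a formal Laurent series $f$ in $s$, whose coefficients are trigonometric polynomials, let $\langle f\rangle$ be its constant term. It vanishes on derivatives in $y$ or $\tau$. Since $W$ is regular at $\mu_{lq}$,
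\[
\nu\langle\Delta(U)\chi\rangle=-\langle W\mathcal L\chi\rangle=0 .
\]

For odd $j$, let $n_j=\langle e^\theta V^j\rangle/j$. This number vanishes unless $q\leq j\leq l$, and $n_q\neq0$. We have
\[
\partial_\tau^2V^{j+2}=(j+2)(j+1)S^2V^j-(j+2)^2V^{j+2},\qquad
\partial_y^2V^j=\mu j^2V^j-j(j+1)S^2V^j .
\]
Eliminating $\langle e^\theta S^2V^j\rangle$, we obtain
\begin{equation}\label{nj}
\big[(j+2)^2+\Omega^2\big]n_{j+2}=(\mu j^2-k^2)\,n_j .
\end{equation}

Write $\Delta(4\arctan V)=Q\sum f_jV^j$, so that $f_1=f_3=0$. Since $V^jX=-\partial_y(V^j)/j$, integration by parts gives
\[
\langle\Delta(U)\chi\rangle=\sum_jf_j\Big\{\big[(j-2)k^2+j\mu\big]n_j+\big[(j+4)\Omega^2-j-2\big]n_{j+2}\Big\}.
\]
By (\ref{nj}) and the equality $\Omega^2+1=k^2-\mu$, the expression in braces equals
\[
\frac{\Omega^2+1}{j+1}\Big\{j(j-1)\,n_j+(j+2)(j+3)\,n_{j+2}\Big\}.
\]
We therefore define, for odd $j\geq3$,
\[
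H_j=j\Big(\frac{j-1}{j+1}f_j+\frac{j+1}{j-1}f_{j-2}\Big).
\]
These numbers do not depend on $l$ or $q$, and $H_3=0$. It suffices to prove that they all vanish.

We have shown that $\sum H_jn_j=0$. By (\ref{nj}), this reads
\begin{equation}\label{C}
\sum_{d\geq0}H_{q+2d}\,\beta_d(l,q)=0,
\end{equation}
where
\[
\beta_d(l,q)=\frac{q!}{d!\,(q+d)!}\Big(\frac{q^2-1}{4(l^2-1)}\Big)^{d}\ \prod_{i=0}^{d-1}\big(l^2-(q+2i)^2\big).
\]
The sum is finite. For each odd $q\geq3$, the relation (\ref{C}) holds for all sufficiently large odd $l$.

One solution of all these relations is
\[
H^*_j=(-1)^{(j-1)/2}(j^2-1).
\]
Indeed, let $a_j$ be the common value of the two sides of (\ref{nj}). Then $\nu(j^2-1)n_j=a_j+a_{j-2}$, so the alternating sum telescopes, and $a_{q-2}=a_l=0$.

The coefficients of (\ref{C}) are rational. Applying $\mathbb Q$-linear maps from $\mathbb C$ to $\mathbb Q$, we may assume that all the $H_j$ are rational.

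\vspace{1ex}
{\em Step 3: Denominators.}

Take $q=3$ and $l=2n+3$ in (\ref{C}), and put $Z_n=(2n+2)!\,H_{2n+3}$. Solving for the last term, we find for all large $n$ that
\[
Z_n=-\sum_{d<n}\binom nd\,\frac{(n+d+2)!}{(2d+2)!}\,\frac{(n+3)!}{(d+3)!}\,\binom{n+2}{2}^{n-d}Z_d .
\]
All the coefficients are integers. After multiplying $H$ by a fixed positive integer, we may therefore assume that $(j-1)!\,H_j$ is an integer for every $j$.

Let $|\cdot|_p$ be the $p$-adic absolute value. For every prime $p$ we have $|1/j!|_p\leq p^{j/(p-1)}\leq2^j$. Hence
\begin{equation}\label{padic}
|H_j|_p\leq2^j .
\end{equation}

\vspace{1ex}
{\em Step 4: Passage to the limit in $l$.}

Let $q$ be large. Then $q-1$ is divisible by a prime power $p^e>512$. Consider the odd integers
\[
l_K=q+2+2p^K,\qquad K\geq e .
\]
They tend to infinity, so (\ref{C}) holds for $l=l_K$ when $K$ is large. In the $p$-adic sense, however, they tend to $q+2$.

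We have $l_K\equiv3\pmod{p^e}$, and so $|l_K^2-1|_p=|8|_p$. Also $|q^2-1|_p\leq p^{-e}$. By (\ref{padic}),
\[
|H_{q+2d}\,\beta_d(l_K,q)|_p\leq 2^{q+2d}\cdot2^{q+2d}\cdot\big(32\,p^{-e}\big)^d=4^q\big(512\,p^{-e}\big)^d .
\]
This bound is independent of $K$ and tends to zero as $d\to\infty$. Each $\beta_d$ is a rational function of $l$, regular at $l=q+2$. We may thus pass to the $p$-adic limit term by term, and (\ref{C}) holds for $l=q+2$.

Only the terms $d=0$ and $d=1$ remain, and they give
\[
\frac{H_{q+2}}{(q+2)^2-1}=-\frac{H_q}{q^2-1}\qquad\text{for all large odd }q .
\]

\vspace{1ex}
{\em Step 5: End of proof.}

By Step 4, there is a constant $c$ such that $H-cH^*$ has finitely many nonzero terms. Suppose that it has a last one, of index $q\geq3$. For this $q$ and large $l$, the relation (\ref{C}) applied to $H-cH^*$ reduces to the term $d=0$, and says that this last term is zero. Hence $H=cH^*$.

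Finally, $H_3=0$ while $H^*_3\neq0$, so $c=0$. This proves Theorem 3.

\section{Isolation of the Sine.}

\subsection{Statement of the result.}

\begin{theorem}
For every $r>0$ there is a $\delta>0$ with the following property. Let $g$ be odd, real, and holomorphic in $|u|<r$, with $g'(0)=1$ and
\[
|g(u)-\sin u|<\delta\qquad\text{for }|u|<r .
\]
If (\ref{nlw}) has one-humped breathers for a sequence of periods decreasing to $2\pi$, then $g(u)=\sin(\alpha u)/\alpha$ for some $\alpha>0$.

More precisely, for any $r$ and $M$, the sine is the only admissible element of $\mathcal G(r,M)$ whose coefficients $g_5,\ldots,g_{L-2}$ are close enough to those of the sine.
\end{theorem}

This has a consequence for perturbations which are not small.

\begin{corollary}
Let $h\not\equiv0$ be odd, real, and analytic near $0$, with $h=O(u^3)$. Let $I$ be the interval of real $\beta$ for which $\sin u+\beta h(u)$ has a negative cubic coefficient. The set of $\beta\in I$ for which this nonlinearity has one-humped breathers with periods decreasing to $2\pi$ has no accumulation point in $I$.
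\end{corollary}

\subsection{Proof of Theorem 4.}

If $g$ is as in the first statement, we normalize it to $\alpha g(u/\alpha)$, where $\alpha^2=-6g_3$. For small $\delta$ the normalized function lies in a fixed class $\mathcal G(r/2,M)$, and its first coefficients are close to those of the sine. It is admissible by Theorem 1. It therefore suffices to prove the second statement.

Suppose that $g^{(n)}\neq\sin$ are admissible, and that
\[
\eta_n=\max_{m<L}\big|(g^{(n)}-\sin)_m\big|\longrightarrow0 .
\]
Both $g^{(n)}$ and the sine satisfy (\ref{Pl}). It follows that $\eta_n>0$. It also follows, by induction on the degree, that each Taylor coefficient of $(g^{(n)}-\sin)/\eta_n$ is bounded as $n\to\infty$. Along a subsequence, these series converge coefficient by coefficient to a formal series $\Delta=O(u^5)$. By the choice of $\eta_n$, we have $\Delta\neq0$.

Let $U^{(n)}$ be the series (\ref{second}) for $g^{(n)}$, and let $U$ be the one for the sine. Since $U_{lq}$ is polynomial in the coefficients of $g$, the quotient
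\[
\big(U^{(n)}_{lq}-U_{lq}\big)/\eta_n
\]
converges in a fixed finite-dimensional space of rational functions of $\mu$. Its limit is the coefficient $W_{lq}$ of the solution of (\ref{lin}).

By Theorem 2 and (\ref{sgs}), the quotients have no pole in $0<|\mu|<\mu_0$. This is a linear condition, so it passes to the limit. Theorem 3 then gives $\Delta=0$, which is a contradiction.

\subsection{Proof of the Corollary.}

Suppose that $\beta_0\in I$ is an accumulation point. Let $\beta$ range over a small connected complex neighborhood of the segment from $0$ to $\beta_0$. The normalized nonlinearities lie in one class $\mathcal G(r,M)$ and depend holomorphically on $\beta$.

By Theorem 1, admissibility amounts to the vanishing of holomorphic functions of $\beta$, and it holds on a set which accumulates at $\beta_0$. It therefore holds for all these $\beta$. By Theorem 4, $\sin u+\beta h$ is then a scaled sine for all small $\beta$.

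A scaled sine satisfies $g_5=\frac3{10}g_3^2$. Since $g_3$ and $g_5$ are affine in $\beta$, the coefficient $g_3$ must be constant. The scaling is thus trivial, and $h=0$. This is a contradiction.

\section{Breathers of Finite Amplitude.}

\subsection{Statement of the result.}

\begin{theorem}
Let $\mathcal O$ be a complex neighborhood of $[-2\pi,2\pi]$, and let $2\pi<T_1<6\pi$. There is a $\delta>0$ with the following property. Let $g$ be odd, real, and holomorphic in $\mathcal O$, with $g'(0)=1$ and $|g-\sin|<\delta$ in $\mathcal O$. If (\ref{nlw}) has one-humped breathers for infinitely many periods in $(2\pi,T_1]$, then $g(u)=\sin(\alpha u)/\alpha$ for some $\alpha>0$.
\end{theorem}

{\em Remark:} The breathers are not assumed to be close to (\ref{sg}), or to depend continuously on the period.

\subsection{Proof of Theorem 5.}

For small $\delta$, the normalized nonlinearity lies in a fixed class $\mathcal G(r,M)$. By Theorems 1 and 4, it suffices to find one-humped breathers for infinitely many $\mu\leq\mu_1$. We may thus assume that infinitely many of the given values of $\mu$ lie in
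\[
J=[\mu_1/2,\mu_2],\qquad\mu_2=(T_1/2\pi)^2-1<8 .
\]
We shall show that a one-humped breather then exists for every $\mu\in J$.

\vspace{1ex}
{\em Step 1: The decaying solution is analytic in $y$ and $\mu$.}

For $\mu$ in a complex neighborhood of $J$, the factors on the left of (\ref{rec}) are bounded away from zero. The contraction principle, in the norm $\sum|U_{lq}|s_1^l$ with $s_1$ small, shows that (\ref{second}) converges for $|s|\leq s_1$. Its sum is holomorphic in $\mu$ and continuous in $g$.

Put $s=4\kappa e^{-\kappa y}$, and call this solution $U_g$. For the sine, it is the breather (\ref{sg}). There is a fixed $Y$ such that $U_g$ is defined for $y$ near $[Y,\infty)$, and such that $m_g=\int U_g^2\,d\tau$ has a negative derivative in $y$ on $[Y,\infty)$.

We continue $U_g$ to the left by solving the Cauchy problem in $y$, in $H^1\times L^2$, along horizontal segments. For the sine and real parameters, the solution stays in a compact subset of $(-2\pi,2\pi)$. By continuous dependence, $U_g$ exists for $y\geq-1$ when $\delta$ is small. It is holomorphic in $\mu$ and in the starting point of the segment, hence in $(y,\mu)$ near $[-1,Y]\times J$. There it is uniformly close to (\ref{sg}).

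\vspace{1ex}
{\em Step 2: The center.}

For the sine, $m'$ is positive for $y<0$ and negative for $y>0$, and its zero is simple. For small $\delta$, the function $m_g'$ therefore has exactly one zero $y_0(\mu)$ in $[-1,\infty)$. It is positive before this zero and negative after it, and $y_0$ is analytic on $J$.

By Lemma 1, a one-humped breather with $\mu\in J$ is a translate of $U_g$. Its center is a critical point of $m_g$ beyond which $m_g$ does not increase, so it is $y_0(\mu)$. The analytic function
\[
\mu\longmapsto\partial_yU_g\big(y_0(\mu),\cdot,\mu\big)
\]
thus has infinitely many zeros in $J$, and vanishes identically.

Reflecting $U_g$ about $y_0(\mu)$ gives a one-humped breather for every $\mu\in J$. In particular there is one for every $\mu\in[\mu_1/2,\mu_1]$. This proves Theorem 5.

\section{Appendix: Bibliographical Remarks.}

We group the closest work by method, and indicate what has been borrowed from it.

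\vspace{1ex}
1) {\em Series.} The two formal solutions, and the idea of determining $g_l$ from the cancellation of the pole in the third harmonic, are due to Kichenassamy \cite{K}. He needs all these poles, starting with $\mu_{53}=-1/3$, which corresponds to $\varepsilon=i/\sqrt2$. Theorem 2 uses the same mechanism on the poles near $0$. What is new is that Theorem 1 derives their cancellation from the existence of real breathers.

\vspace{1ex}
2) {\em Perturbation of the sine-Gordon breather.} The first-order conditions were studied by Birnir, McKean and Weinstein \cite{BMW} and by Denzler \cite{D1}. Denzler solved them for perturbations analytic in an arbitrarily small neighborhood of $0$, and removed the one exceptional direction at second order in \cite{D2}.

Theorem 3 is a counterpart of his first-order result for odd formal series. The use of explicit solutions of the linearized equation, and of an expansion in powers of $\tan(u/4)$, follows these papers. The function (\ref{chi}) is obtained by linearizing Hirota's three-soliton solution \cite{H}. The $p$-adic interpolation of Step 4 is in the spirit of Skolem's method for Diophantine equations; we know of no earlier published use of it for breathers.

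The conjecture that breathers occur only for isolated nonlinearities, up to scaling, is recorded in \cite{Li}. Theorems 4 and 5 prove that the sine is isolated, among odd nonlinearities with infinitely many one-humped breathers.

\vspace{1ex}
3) {\em Exponential asymptotics.} Segur and Kruskal \cite{SK} located the obstruction to small breathers near the complex poles of $S$. This was made rigorous, for odd analytic nonlinearities, by Gomide, Guardia, Seara and Zeng \cite{GGSZ}, who also showed that the obstruction is present for generic $g$. Lemma 2 is an estimate of the kind they use.

We do not compute any Stokes constant. The equations omitted in Lemma 3 play the role of all of them, to all orders in $\mu$. This is what allows us to treat nonlinearities for which the first Stokes constant vanishes.

\vspace{1ex}
4) {\em Other restrictions.} Coron \cite{C} showed that the period of a breather cannot be less than $2\pi$. Kowalczyk, Martel and Mu\~noz \cite{KMM} excluded small breathers which are odd in $x$. Kowalczyk and Martel \cite{KM} showed that breathers of small energy decompose into finitely many separated humps. Mandel \cite{M} characterized the sine-Gordon breather among solutions of a separated form. None of these results is used here.

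\end{document}
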